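# Non-Backtracking Reweighted Least Squares for Exact Matrix Completion from 2r+1 Entries per Row

Claude

*Autonomous unpublished manuscript*

**Abstract.** We propose a polynomial-time algorithm for completing an $n\times n$ matrix of rank $r$ with independent Gaussian factors from a random regular pattern of entries. For every fixed $r$ above an absolute constant, we prove that **$2r+1$ entries per row and column** suffice for exact recovery, with probability tending to one as $n\to\infty$. First, this is optimal up to one entry per row, since $2r-1$ entries per row do not determine the matrix. Secondly, the sample size carries no logarithmic factor, although every entry is recovered. Thirdly, the guarantee is global: the algorithm needs no side information and converges to the ground truth at a linear rate.

## 1 Introduction

Completing a low-rank matrix from a few of its entries is a basic task in recommender systems, signal processing and statistics. An $n\times n$ matrix of rank $r$ has $d_f=r(2n-r)$ degrees of freedom, so about $2r$ entries per row are necessary. A central question is whether a tractable method can work at this limit when the observed positions are random.

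For independently sampled entries, nuclear norm minimization [5] is now known to succeed with $O(\mu rn\log n)$ samples, where $\mu$ is the coherence [10, 27]. The logarithm is unavoidable in that model, because otherwise some rows are missed. Such bounds therefore do not explain what happens near $d_f$.

Experiments suggest that much more is possible. Kümmerle and Sigl [17] conditioned the pattern on having enough entries in each row and column. They found that their harmonic mean iteratively reweighted least squares algorithm (`HM-IRLS`) recovers random matrices from barely more than $d_f$ entries. Their recovery theorems rest on a null space property, which entrywise sampling does not have, and they left the explanation of this behavior open. Later IRLS guarantees are local and use at least order $rn\log n$ entries [16], or again assume a null space property [15].

### 1.1 Contribution of this paper

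We prove that matrix completion is tractable within one entry per row of the counting bound. We use random regular patterns, in which no row or column is undersampled. For each sufficiently large fixed rank, our algorithm recovers the whole matrix from

$$m=(2r+1)n=d_f+n+r^2$$

entries. To our knowledge, exact polynomial-time recovery in this model was not previously established at any constant degree for rank greater than one.

The algorithm differs from `HM-IRLS`, but reweighting is again what makes it work. At degree $2r+1$, a local least squares step multiplies a small squared error by $1+o(1/r)$, so it is critical. Weights that use the error covariances of the preceding step improve this factor to $1-c/r$.

The second main ingredient is a uniform $\ell_1$ lower bound for the linearized sampling operator at the same degree. It turns approximate recovery into exact recovery without fresh samples.

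### 1.2 Outline

Section 2 fixes the model and collects background. Section 3 describes the algorithm, and Section 4 states the results and compares them with earlier work. Section 5 contains the analysis. The appendices prove the preliminary lemmas and treat the initialization.

## 2 Notation and background

### 2.1 General notation and problem setting

The rows $i$ and columns $j$ are the vertices of a bipartite graph $G$ whose edges are the observed positions. The letters $a,b$ denote vertices of either kind. We take $G$ uniformly at random among $d$-regular bipartite graphs. Unless stated otherwise,

$$d=2r+1,\qquad D=d-1=2r.$$

Independently of $G$, the vertices carry independent factors $x_a\sim N(0,I_r/r)$, with directions $\theta_a=x_a/|x_a|$. The ground truth is $(X_0)_{ij}=\langle x_i,x_j\rangle$. We observe $y_{ab}=\langle x_a,x_b\rangle$ on the edges of $G$.

The constants $c,C$ and those implied by $O(\cdot)$ and $\lesssim$ are absolute, unless a subscript shows a dependence. The rank exceeds an absolute constant, and $o(\cdot)$ refers to $r\to\infty$. In contrast, $o_n(1)$ and "with high probability" (w.h.p.) refer to $n\to\infty$ with $r$ fixed. We set

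$$\alpha=r^{-400},\qquad \delta=r^{-5000}.$$

These exponents are not optimized. Terms of size $e^{-cr}$ are negligible against all such powers.

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. A *field* $h=(h_a)$ assigns a vector in $\mathbb R^r$ to each vertex. We put $|h|_1=\sum_a|h_a|$ and $|h|_2^2=\sum_a|h_a|^2$, and $h_U$ is the restriction of $h$ to a vertex set $U$.

For $A\in GL_r$, the field $A\cdot x$ with values $Ax_i$ and $A^{-T}x_j$ also factors $X_0$. The normalized linearization of the sampling map, cf. [23], is

$$(Jh)_{ab}=\langle h_a,\theta_b\rangle+\langle\theta_a,h_b\rangle .$$

It annihilates the *trivial fields* $\Gamma\star\theta$, which have values $\Gamma\theta_i$ and $-\Gamma^T\theta_j$ for a matrix $\Gamma\in\mathbb R^{r\times r}$.

### 2.2 Random graphs and random matrices

We use the following standard facts.

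**(F1)** We may generate $G$ by matching half-edges uniformly, since the result is simple with probability bounded away from zero [26]. The empirical distribution of neighborhoods of any fixed depth, with their factors, converges in probability to that of the $d$-regular tree.

**(F2)** W.h.p., every set $U$ of at most $r^{-3}n$ vertices spans at most $2|U|$ edges. Indeed, the expected number of violating sets of size $s$ is at most $(Cd^2s/n)^s$. By Hall's theorem, the edges inside $U$ can then be oriented with out-degrees at most two.

**(F3)** Let $S=\sum_k\omega_k\omega_k^T$ be formed from between $3r/2$ and $2r+1$ independent uniform unit vectors. Every fixed moment of $\|S\|$ and $\|S^{-1}\|$ is bounded for large $r$. For $2r+O(1)$ vectors, both norms are below $10$ except with probability $e^{-cr}$, and in every $L^p$,

$$\operatorname{tr}S^{-1}/r\to1,\qquad \operatorname{tr}S^{-2}/r\to2.$$

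This follows from the Marchenko–Pastur law and Gaussian singular value bounds, e.g. [6], by normalizing Gaussian vectors. We call a function of the $\omega_k$ *tame* if each of its moments is bounded for large $r$.

**(F4)** (Kashin's theorem.) Except with probability $e^{-cr}$, $d$ independent uniform unit vectors satisfy $\sum_k|\langle v,\omega_k\rangle|\ge c\sqrt r\,|v|$ for all $v$.

**(F5)** (Efron–Stein and Burkholder inequalities.) Let $F$ be a function of $D$ independent variables, and let $F^{(k)}$ not depend on the $k$-th one. For $p\ge2$,

$$\|F-\mathbb EF\|_p\le C_p\sqrt D\,\max_k\|F-F^{(k)}\|_p.$$

### 2.3 Least squares with 2r random directions

Let $\omega_0,\dots,\omega_D$ be independent uniform unit vectors. Put

$$S=\sum_{k=1}^D\omega_k\omega_k^T,\qquad \kappa(\lambda)=\frac1r\,\mathbb E\operatorname{tr}(S+\lambda)^{-1},\qquad \kappa=\kappa(0).$$

The next two lemmas quantify the gains from regularization and from reweighting. They are proved in Appendix A.

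**Lemma 1.** *Uniformly for $0\le\lambda\le400$, we have $1-\lambda\kappa(\lambda)\ge c$ and*

$$\frac{\kappa(\lambda)}{1-\lambda\kappa(\lambda)}\le1-c\lambda+o(1/r).$$

*Moreover, $\gamma=\langle\omega_0,S^{-1}\omega_0\rangle$ has mean $\kappa=1+o(1/r)$, variance $(2+o(1))/r$, and $\|\gamma-\kappa\|_p\le C_pr^{-1/2}$.*

For positive $s_1,\dots,s_D$, least squares with weights $1/s_k$ has the coefficient vectors

$$L_k=\Big(\sum_l\omega_l\omega_l^T/s_l\Big)^{-1}\omega_k/s_k.$$

**Lemma 2.** *Let $(\xi_k,\chi_k)$ be i.i.d. and independent of the $\omega_k$. Assume $\chi\ge0$, $\mathbb E\xi=0$, $|\xi|\le1/2$ and $\mathbb E\xi^2\lesssim1/r$. If $s_k=1+\eta\xi_k$ with $0<\eta\le1$, then for some $\Lambda_1\in[c,C]$,*

$$\frac1r\,\mathbb E\sum_k|L_k|^2\chi_k\le\kappa\,\mathbb E\chi-\Lambda_1\eta\,\mathbb E[\xi\chi]+C\eta^2\Big(\mathbb E[\xi^2\chi]+\frac{\mathbb E\chi}r\Big).$$

## 3 Non-backtracking reweighted least squares algorithm

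The algorithm passes *messages* $(\omega,\varphi)$ along half-edges. Here $\omega$ is a unit vector and $\varphi>0$, and the intended meaning is $\varphi x_b\approx\omega$ for the sender $b$.

**Initial messages.** Let $\ell$ be the least odd integer exceeding $3\log n$. For a half-edge $e$ at a row and a half-edge $f$ at a column, put

$$Z_{ef}=\frac{dn}{rD}\sum_P\ \prod_{ab\in P}\frac{y_{ab}}2. \tag{1}$$

The sum is over self-avoiding paths of length $\ell$ from that row to that column which neither start with $e$ nor end with $f$. Let $\hat U\hat\Sigma\hat V^T$ be the rank-$r$ truncated SVD of $Z$. The rows of $\hat U\hat\Sigma^{1/2}$ and $\hat V\hat\Sigma^{1/2}$ assign a vector $\hat W_e$ to every half-edge. The initial message on $e$ is

$$\omega=\hat W_e/|\hat W_e|,\qquad\varphi=\beta_0\min(|\hat W_e|,10). \tag{2}$$

**Updates.** To send a message along one edge, a vertex $a$ uses the messages $(\omega_k,\varphi_k)$ from its other $D$ neighbors $b_k$. It computes

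$$\hat x(\lambda,s)=\arg\min_v\ \sum_{k=1}^D\frac{(\varphi_ky_{ab_k}-\langle v,\omega_k\rangle)^2}{s_k}+\lambda|v|^2 \tag{3}$$

and sends

$$\omega=\frac{\hat x}{|\hat x|},\qquad\varphi=\frac{\beta_1}{\max(\beta_2|\hat x|,1/2)}. \tag{4}$$

A *ridge round* at level $\tau$ uses $\hat x(\tau,\mathbf 1)$. A *double round* consists of two updates.

1. The first uses $\hat x(0,\mathbf 1)$. With $\bar M=S^{-1}/\max(1,\|S^{-1}\|/10)$ and $P=I-\omega\omega^T$, it attaches to the outgoing message the traceless matrix
$$N=P\bar MP-\frac{\operatorname{tr}(P\bar M)}{r-1}P.$$
2. The second computes the direction $\tilde\theta$ of $\hat x(0,\mathbf 1)$ and then uses $\hat x(0,\tilde s)$, where $\tilde s_k=1+\eta\,\xi_k(\tilde\theta)$ and
$$\xi_k(\theta)=\operatorname{clip}\langle\theta^k,N_k\theta^k\rangle-\beta_3.$$
Here $\theta^k$ is the normalized projection of $\theta$ onto $\omega_k^\perp$, and clip truncates to $[-r^{-1/3},r^{-1/3}]$.

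The numbers $\beta_0,\dots,\beta_3$ depend only on $r$ and the round. They and the small absolute constants $\eta,\varepsilon_*,c_*$ are specified in Section 5. Finally, let

$$H^2=18d^2n,\qquad\rho_t^2=\delta n\Big(1-\frac{\alpha^2}{16H^2}\Big)^t,\qquad\mu_t=\frac{\alpha\rho_t}{4H^2}.$$

> **Algorithm 1.**
> *Input:* the pattern $G$, the entries $y$, the rank $r$ and an accuracy $0<\varepsilon<1$.
>
> 1. Approximate (1) by color coding (Appendix B), and form the messages (2).
> 2. Set $\tau=400$. While $\tau>\delta/10$, perform a ridge round if $\tau>\varepsilon_*/r$ and a double round otherwise, and multiply $\tau$ by $1-c_*/r$. Then compute $\hat x(0,\mathbf 1)$ at each vertex $a$ from $D$ of its neighbors. Let $u_a$ be its projection onto the ball of radius $2$.
> 3. Declare all vertices active. For $t=0,1,\dots$, update all active vertices by
> $$u_a\leftarrow u_a-\mu_tv_a,\qquad v_a=\sum_{b\sim a,\ b\text{ active}}\operatorname{sign}(\langle u_a,u_b\rangle-y_{ab})\,u_b,$$
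> and deactivate those with $|u_a|>3$. Stop when $\rho_t\le\varepsilon n^{-3\lceil\log_22n\rceil-4}$.
> 4. Repeat $\lceil\log_22n\rceil$ times, simultaneously at all vertices $a$: minimize $\max_{b\in I}|\langle v,u_b\rangle-y_{ab}|$ over $v$ and over sets $I$ of $d-12$ neighbors, and set $u_a\leftarrow v$.
>
> *Output:* $\hat X=(\langle u_i,u_j\rangle)_{i,j}$.

## 4 Convergence results

Running times count arithmetic operations on real numbers. Constants that depend only on $r$ are part of the algorithm.

### 4.1 Exact recovery at degree 2r+1

**Theorem 3.** *There is an absolute constant $r_0$ such that the following holds for every fixed $r\ge r_0$. Let $X_0$ have independent Gaussian factors of rank $r$, and observe it on a uniformly random $(2r+1)$-regular pattern. With probability tending to one as $n\to\infty$, simultaneously for all $0<\varepsilon<1$, Algorithm 1 returns $\hat X$ with*

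$$\|\hat X-X_0\|_F\le\varepsilon.$$

*It uses $n^{O(\log r)}+O_r(n^2\log(1/\varepsilon))$ operations.*

**Remark 4.** The degree cannot be lowered to $2r-1$. If $d\le2r-1$ and $n>r^2$, then $dn<d_f$. The sampling map has locally constant rank near almost every rank-$r$ matrix, so its fibers there have positive dimension. The conditional law of $X_0$ given the data has no atoms, and every method recovers $X_0$ exactly with probability zero.

For $r<r_0$, we can rescale and add a known matrix with Gaussian factors of rank $r_0-r$. Thus degree $2r_0+1$ suffices for all smaller ranks.

### 4.2 Global approximation and local linear convergence

Theorem 3 follows by combining the next two results.

**Theorem 5.** *W.h.p., Steps 1 and 2 take $n^{O(\log r)}$ operations and produce a field $u$ such that, for some orthogonal $Q$,*

$$\max_a|u_a|\le2,\qquad|u-Q\cdot x|_2^2\le\delta n. \tag{5}$$

**Theorem 6.** *W.h.p., for every field $u$ satisfying (5) and every $0<\varepsilon<1$, Steps 3 and 4 return $\hat X$ with $\|\hat X-X_0\|_F\le\varepsilon$. They take $O_r(n^2(\log^2n+\log(1/\varepsilon)))$ operations.*

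Theorem 6 is uniform in the starting point, so all steps can use the same entries.

### 4.3 Discussion and comparison with existing algorithms

Earlier results with $O(n)$ random entries give weak or approximate recovery [4, 13]. On unions of random regular graphs, Gamarnik, Li and Zhang [9] obtain relative error $\varepsilon$ from $O(n\log^2(1/\varepsilon))$ entries. Bhojanapalli and Jain [3] obtain exact recovery on expanders. They require every set of $d$ rows of each factor to be nearly isotropic, which fails for Gaussian factors at constant degree.

Király, Theran and Tomioka [14] singled out $2r$-regular patterns in their conjectures on completability. The rigidity of sparse random graphs is studied through tree recursions in [21]. These works concern identifiability rather than efficient reconstruction at the threshold. For rank proportional to $n$, nonrigorous calculations predict that message passing reaches the counting bound [12].

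Several of our tools have established sources. Self-avoiding path statistics come from community detection [18, 19], and their evaluation by color coding [1] is due to Hopkins and Steurer [11]. Non-backtracking and cavity methods for completion appear in [4, 20, 22]. Lemma 12 and Step 4 adapt expander arguments from [2, 24]. The step sizes follow the theory of subgradient methods for sharp functions [7], and the conserved balance of the two factors appears in [8].

We do not settle degree $2r$, the sharp degree for small ranks, or the behavior of `HM-IRLS` itself. The constants are very large, so Algorithm 1 establishes tractability and is not proposed as a practical solver.

## 5 Theoretical analysis

### 5.1 Basic properties of the messages

We first work on the infinite regular tree, where each message depends only on the factors in its sender's subtree. The *error* of a message sent by a vertex with factor $x$ is $\zeta=\varphi x-\omega$.

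**Definition 7.** A message has *quality* $\tau$ if its joint law with $x$ is invariant under the orthogonal group and

$$\mathbb E\langle\zeta,\omega\rangle=0,\qquad\mathbb E|\zeta|^2\le\tau,\qquad\|\zeta\|_6\le K\sqrt\tau.$$

The absolute constant $K$ is fixed after Lemma 9. Throughout, $r^{-5001}\le\tau\le400$.

Consider a receiver with factor $x=|x|\theta$ and i.i.d. incoming messages of quality $\tau$. We condition on $\theta$. The data in (3) are $|x|(p_k+\nu_k)$, where $p_k=\langle\theta,\omega_k\rangle$ and

$$\nu_k=\langle\theta,\zeta_k\rangle=p_k\zeta_k^\parallel+\sqrt{1-p_k^2}\,\zeta_k^\perp,\qquad\zeta_k^\parallel=\langle\zeta_k,\omega_k\rangle,\quad\zeta_k^\perp=\langle\zeta_k,\theta^k\rangle. \tag{6}$$

By invariance, $\omega_k$ is uniform and is independent of $(\zeta_k^\parallel,\zeta_k^\perp,\xi_k(\theta))$. The last coordinate is present only if a matrix $N_k$ is attached, and we choose $\beta_3$ to center it. The law of this triple is unchanged if $\theta^k$ is replaced by an independent uniform unit vector in $\omega_k^\perp$. In particular, $\zeta_k^\perp$ is symmetric given the other two coordinates.

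Writing $\tau'=\mathbb E|\zeta_k|^2\le\tau$, we obtain, for every tame $\Pi$,

$$\mathbb E[\nu_k\mid\omega_k]=0,\qquad\mathbb E\nu_k^2=\tau'/r,\qquad\|\Pi\nu_k\|_6\lesssim\sqrt{\tau/r}. \tag{7}$$

For each estimate used by the algorithm, the relative error $e=(\hat x-x)/|x|$ does not depend on $|x|$. We also use repeatedly that a rotation-invariant function of $\omega_1,\dots,\omega_D$ is independent of any single $\omega_k$.

**Lemma 8.** *Let $e$ be the relative error of $\hat x(\lambda,\mathbf 1)$, where $\lambda\in\{0,\tau\}$. Then $\mathbb E\langle\theta,e\rangle=-\lambda\kappa(\lambda)$. We have $\mathbb E|e|^2\le\tau\kappa(\tau)$ if $\lambda=\tau$, and $\mathbb E|e|^2=\kappa\tau'$ if $\lambda=0$. In both cases,*

$$\big\|\langle\theta,e\rangle-\mathbb E\langle\theta,e\rangle\big\|_3\lesssim\sqrt{\tau/r},\qquad\big\||e|^2-\mathbb E|e|^2\big\|_3\lesssim\tau/\sqrt r.$$

*Proof.* With $R=(S+\lambda)^{-1}$, we have $e=R(\sum_k\nu_k\omega_k-\lambda\theta)$. Hence (7) gives the mean of $\langle\theta,e\rangle$ and

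$$\mathbb E|e|^2=\frac1r\,\mathbb E\operatorname{tr}\big[R^2(\tau'S+\lambda^2)\big].$$

This proves the second-moment claims. Also $\|\Pi e\|_6\lesssim\sqrt\tau$ for tame $\Pi$.

Let the superscript $(k)$ indicate that equation $k$ is omitted. Then

$$e-e^{(k)}=\frac{R^{(k)}\omega_k}{1+\langle\omega_k,R^{(k)}\omega_k\rangle}\big(\nu_k-\langle\omega_k,e^{(k)}\rangle\big). \tag{8}$$

The vector $\omega_k$ is independent of $e^{(k)}$ and $R^{(k)}$. Therefore both the last factor in (8) and $e-e^{(k)}$ have $L^6$ norm $O(\sqrt{\tau/r})$. For the same reason,

$$\|\langle R^{(k)}\theta,\omega_k\rangle\|_6\lesssim r^{-1/2},\qquad\|\langle R^{(k)}e^{(k)},\omega_k\rangle\|_6\lesssim\sqrt{\tau/r}.$$

Omitting an equation thus changes $\langle\theta,e\rangle$ by $O(\sqrt\tau/r)$ and $|e|^2$ by $O(\tau/r)$ in $L^3$. Apply (F5). ∎

We choose $\beta_2=(1+\mathbb E\langle\theta,e\rangle)^{-1}$. Then $\beta_2\hat x=|x|(\theta+g)$, where $g_\parallel=\langle\theta,g\rangle$ has mean zero. We choose $\beta_1$ so that the outgoing error satisfies $\mathbb E\langle\zeta,\omega\rangle=0$. The next lemma shows that the normalization (4) costs almost nothing.

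**Lemma 9.** *Put $\sigma=\mathbb E|g|^2$ and $\Delta=|g|^2-\sigma$. Suppose that $\|g\|_6^2\le4\tau$ and $\|g_\parallel\|_3,\|\Delta\|_3\le L\sqrt{\tau/r}$. If $r$ is large in terms of $L$, the outgoing message satisfies:*

1. $\mathbb E|\zeta|^2=\sigma+O_L\big(\sqrt{\tau/r}\,\|\Delta\|_3+\tau^{3/2}/r\big)$;
2. $\|\zeta\|_6\le C_0\sqrt\tau$, *with $C_0$ independent of $L$;*
3. $\|\zeta+g\|_2\lesssim\tau$ *and* $\|\langle\zeta,\omega\rangle\|_2=O_L(\sqrt{\tau/r})$.

*Proof.* Let $z=x/\max(\beta_2|\hat x|,1/2)$, so that $\zeta=\beta_1z-\omega$ and $|z|\le2|x|$. Put $w=(2g_\parallel+\Delta)/(1+\sigma)$ and $\varsigma=\sqrt{\tau/r}$. Then $\mathbb Ew=0$ and $|\theta+g|^2=(1+\sigma)(1+w)$.

On the event $\{|w|\le1/2,\ |x|\ge3/4\}$, we have $\beta_2|\hat x|>1/2$, so

$$|z|^2=\frac1{(1+\sigma)(1+w)},\qquad\langle z,\omega\rangle=\frac{1+g_\parallel}{(1+\sigma)(1+w)}.$$

The complement has probability $O_L(\varsigma^3)$, and $|x|$ is independent of $(g_\parallel,w)$. Expanding to second order gives

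$$(1+\sigma)\,\mathbb E|z|^2=1+\mathbb Ew^2+O_L(\varsigma^3),$$

$$(1+\sigma)\,\mathbb E\langle z,\omega\rangle=1+\mathbb Ew^2-\mathbb E[g_\parallel w]+O_L(\varsigma^3).$$

Consequently,

$$1+\mathbb E|\zeta|^2=\frac{\mathbb E|z|^2}{(\mathbb E\langle z,\omega\rangle)^2}=(1+\sigma)\big(1+\mathbb E[w(2g_\parallel-w)]+O_L(\varsigma^3)\big).$$

Since $2g_\parallel-w=(2\sigma g_\parallel-\Delta)/(1+\sigma)$, claim 1 follows. The same formulas give $|\beta_1-1|\le5\tau$ and the bound on $\langle\zeta,\omega\rangle$.

If $|x|\ge3/4$, then either $|g|\ge1/3$, or $z-\omega=-g/|\theta+g|$ with $|\theta+g|^{-1}\le2|x|$. In both cases,

$$|z-\omega|\le C(1+|x|)|g|,\qquad|z-\omega+g|\le C(1+|x|)|g|^2.$$

As $\mathbb P(|x|<3/4)\le e^{-cr}$, the remaining claims follow. ∎

We fix $K=2\max(C_0,1)$.

### 5.2 Contraction of the error

**Proposition 10.** *There are absolute constants $\eta,\varepsilon_*,c_*>0$ such that the round prescribed in Step 2 turns messages of quality $\tau$ into messages of quality $(1-c_*/r)\tau$.*

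*Proof.* Lemma 9 will supply the $L^6$ bound, so the task is to estimate the second moment.

*Ridge round.* Lemmas 8 and 1 give

$$\sigma\le\frac{\tau\kappa(\tau)}{1-\tau\kappa(\tau)}\le\tau\big(1-c\tau+o(1/r)\big),\qquad\|\Delta\|_3\lesssim\tau/\sqrt r.$$

Lemma 9 applies and adds $O(\tau^{3/2}/r)$. This is absorbed because $\sqrt\tau/r\le\tau/\sqrt r+r^{-3/2}$. For $\tau>\varepsilon_*/r$, the relative gain is therefore at least $c\varepsilon_*/r$.

*First half of a double round.* Now let $\tau\le\varepsilon_*/r$, and let $\tau'\le\tau$ be the second moment of the input error. By Lemmas 8 and 9, the intermediate message has quality $2\tau$ and

$$\tau_1:=\mathbb E|\zeta|^2=\tau'+o(\tau/r),\qquad\tau_\parallel:=\mathbb E\langle\zeta,\omega\rangle^2\lesssim\tau/r. \tag{9}$$

Here $g=e$. By (7) and (F3),

$$\mathbb E\langle e,S^{-1}e\rangle=\frac{\tau'}r\,\mathbb E\operatorname{tr}S^{-2}=(2+o(1))\tau'.$$

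Lemma 9 gives $\|P\zeta+e\|_2=o(\sqrt\tau)$. Using (F3) to remove the truncation in $\bar M$, we obtain

$$\mathbb E\langle\zeta,N\zeta\rangle=\mathbb E\langle e,(S^{-1}-I)e\rangle+o(\tau)=\tau'+o(\tau). \tag{10}$$

Thus $N$ predicts the directions in which the error is large.

*Second half, with the true direction.* At the next vertex, let $e(s)$ be the relative error of $\hat x(0,s)$. Write $e=e(\mathbf 1)$, $\tilde e=e(\tilde s)$ and $e^*=e(s^*)$, where $s_k^*=1+\eta\xi_k(\theta)$. The normal equations give

$$|e(s')-e(s)|\le\Pi\Big(\sum_k(s_k'-s_k)^2\,\mathrm{res}_k(s)^2\Big)^{1/2}, \tag{11}$$

where $\mathrm{res}_k(s)=\nu_k-\langle\omega_k,e(s)\rangle$ and $\Pi=C\|S^{-1}\|\|S\|^{1/2}$. For $s=\mathbf 1$ and $s=s^*$, omitting equation $k$ as in (8) shows that $\|\mathrm{res}_k(s)\|_6\lesssim\sqrt{\tau/r}$.

Split $e^*=\sum_kL_k\nu_k$ into two parts according to (6). They are uncorrelated, by the symmetry of $\zeta_k^\perp$.

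The parallel part has second moment $\kappa\tau_\parallel$ when $s=\mathbf 1$. By (11), applied to this part of the noise, the weights change it by $O(r^{-1/3}\sqrt{\tau_\parallel})$ in $L^2$. By (9), its second moment is therefore $\kappa\tau_\parallel+o(\tau/r)$.

The perpendicular part has second moment $r^{-1}\mathbb E\sum_k|L_k|^2\chi_k$, where $\chi_k=(r-1)(\zeta_k^\perp)^2$. Averaging over the unit sphere of $\omega_k^\perp$ gives

$$\mathbb E\chi=\tau_1-\tau_\parallel,\qquad\mathbb E[\xi\chi]=\frac{2\,\mathbb E\langle\zeta,N\zeta\rangle}{r+1}+o(\tau/r),\qquad\mathbb E[\xi^2\chi]\lesssim\frac\tau r.$$

Clipping is negligible here, because the unclipped quadratic form has $L^p$ norm $O_p(r^{-1/2})$ for every $p$. Lemma 2, (9) and (10) now yield

$$\mathbb E|e^*|^2\le\tau'(1-c\eta/r)+C\eta^2\tau/r+o(\tau/r)\le\tau(1-c_1/r), \tag{12}$$

once $\eta\le1/100$ is fixed sufficiently small. The constant $c_1>0$ does not depend on $\varepsilon_*$.

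*Second half, with the estimated direction.* If $|p_k|\le1/2$, Taylor's formula gives

$$|\tilde s_k-s_k^*|\le|\langle w_k,e\rangle|+C|e|^2,$$

where $w_k\perp\theta$ is bounded and depends only on message $k$. The vector $e^{(k)}$ is independent of $w_k$, and its law is invariant under rotations fixing $\theta$. Together with (8), this gives

$$\|\tilde s_k-s_k^*\|_3\lesssim\sqrt{\tau/r}+\tau\lesssim\sqrt{\varepsilon_*}/r.$$

Apply Hölder's inequality in (11), recalling that $\Pi\le C$ except with probability $e^{-cr}$. We obtain

$$\|\tilde e-e^*\|_2\lesssim\frac{\sqrt{\varepsilon_*\tau}}r,\qquad\|e^*-e\|_3\lesssim\sqrt{\tau/r},\qquad\|\tilde e-e\|_6+\|e^*-e\|_6\lesssim r^{-1/3}\sqrt\tau.$$

Interpolation between $L^2$ and $L^6$ gives $\|\tilde e-e^*\|_3\lesssim\sqrt{\tau/r}$. With Lemma 8, it follows that $\|\langle\theta,\tilde e\rangle\|_3\lesssim\sqrt{\tau/r}$ and $\|\tilde e\|_6^2\le2\tau$.

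In particular, $\beta_2=1+O(\sqrt{\varepsilon_*}/r)$, and Lemma 9 applies with $\|\Delta\|_3\lesssim\tau$. By (12), the outgoing error has second moment at most

$$\tau\big(1-c_1/r+C\sqrt{\varepsilon_*}/r\big).$$

Choose $\varepsilon_*$ small, and then $c_*$. ∎

### 5.3 Global approximation

For a half-edge $e$ at $a_0$, define

$$W_e^{(t)}=\sum_{a_0,\dots,a_t}\ \prod_{k=1}^t\frac{y_{a_{k-1}a_k}}2\ x_{a_t},$$

summing over non-backtracking walks that do not start with $e$. On the tree, this is a Kesten–Stigum martingale with conditional mean $x=x_{a_0}$. Its conditional second moment is $m_t|x|^2$, where

$$m_0=1,\qquad m_{t+1}=1-\frac1D+\varpi m_t,\qquad\varpi=\frac{r+2}{2r}\le0.6.$$

It therefore converges in $L^2$ to a limit $W$ with $\mathbb E[|W|^2\mid x]\le2.5|x|^2$. Although $W$ is defined through the unknown factors, Step 1 approximates it. The following lemma is proved in Appendix B.

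**Lemma 11.** *Step 1 takes $n^{O(\log r)}$ operations. For every $\epsilon>0$, all sufficiently large $t$, and then all sufficiently large $n$, with probability at least $1-\epsilon$ there is an orthogonal $Q$ with $\sum_e|\hat W_e-QW_e^{(t)}|^2\le\epsilon n$.*

*Proof of Theorem 5.* Use $W$ in (2), and choose

$$\beta_0^{-1}=\mathbb E\big[\langle x,W\rangle\min(1,10/|W|)\big]\ge1-\mathbb E\big[|x||W|^2\big]/10\ge1/2.$$

The resulting message has quality $400$. By Proposition 10 and Lemma 8, after $O(r\log r)$ rounds the output on the tree satisfies $\mathbb E|u_a-x_a|^2\le\delta/4$.

Step 2 is a rotation-equivariant local map of fixed depth. It is continuous except where $W=0$, some $S$ is singular, some estimate (3) vanishes, or $\tilde\theta=\pm\omega_k$. We check that these are null events.

Rotate the $D$ subtrees of a vertex independently. The quantities concerned are piecewise real-analytic in these rotations, so it suffices that no branch vanishes identically. A sum $\sum_k\varphi_ky_{ab_k}\omega_k/s_k$ is nonzero when its terms lie in an open half-space. This can be arranged, since $s_k>0$ on every branch. The same argument gives $\mathbb P(W=0)=\mathbb P(W=0)^D$, so this probability is zero. Finally, by (8), $\tilde\theta$ lies in the span of $\theta+e^{(k)}$ and $R^{(k)}\omega_k$, which generically does not contain $\omega_k$.

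By (F1) and Lemma 11, the empirical law of the inputs to Step 2, with $\hat W$ replaced by $Q^T\hat W$, converges weakly in probability to the tree law. The continuous mapping theorem applies. The bound $|Q^Tu_a-x_a|\le2+|x_a|$ gives uniform integrability, and (5) follows. ∎

### 5.4 Lower bounds for the linearized operator

Call a vertex *good* if the directions of its neighbors satisfy (F4), and its factor and those of its neighbors have norms in $[0.9,1.1]$. By (F1), w.h.p. all but $e^{-cr}n$ vertices are good. The next lemma controls a field on any small set of vertices.

**Lemma 12.** *Assume (F2). Let $h$ be supported on good vertices, let $B\ge1$ be an integer, and let $|U|\le r^{-6B-3}n$. Then*

$$|h_U|_1\le Cr^{-1/2}|Jh|_1+r^{-B}|h|_1.$$

*Proof.* Let $U^+$ consist of $U$ and its neighbors, and orient its edges as in (F2). Let $a\in U$. On an edge directed from $b$ to $a$, use $|\langle h_a,\theta_b\rangle|\le|(Jh)_{ab}|+|h_b|$. On an edge leaving $a$, use the bound $|h_a|$. Summing and applying (F4) gives

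$$c\sqrt r\,|h_U|_1\le|Jh|_1+4|h_{U^+}|_1.$$

Iterate $3B$ times, using $|U^+|\le r^2|U|$ and $4/(c\sqrt r)\le r^{-1/3}$. ∎

For the analysis only, delete each edge independently with probability $q=r^{-4}$. Let $G'$ be the remaining graph and $J'$ its operator.

**Lemma 13.** *W.h.p., $J'^TJ'$, and hence $J^TJ$, has at most $Cr^2\alpha n$ eigenvalues in $[0,\alpha]$.*

*Proof.* Give the $h_a$ independent $N(0,I/\alpha)$ priors, and observe $J'h$ with unit Gaussian noise. The posterior covariance is $(J'^TJ'+\alpha)^{-1}$. If only the edges in a subtree of depth $k$ are used, the covariance at its root satisfies

$$\Sigma_a=\Big(\alpha I+\sum_b\theta_b\theta_b^T/t_b\Big)^{-1},\qquad t_b=1+\langle\theta_a,\Sigma_b\theta_a\rangle,$$

where $b$ runs over the retained children. By induction, $\Sigma_b$ is rotation invariant and independent of $\theta_b$. Thus $t_b$ is independent of $(\theta_a,\theta_b)$. Let $T_k=1+\mathbb E\operatorname{tr}\Sigma_a/r\le1+1/\alpha$.

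Consider depth $k+2$, and suppose first that no edge in the top two levels is deleted. A posterior covariance is bounded by the covariance of any unbiased linear estimator. Use unweighted least squares at each child $b$. Given the directions in these levels, the mean of $t_b$ is then at most

$$\chi_b=1+T_k\gamma_b,\qquad\gamma_b=\langle\theta_a,S_b^{-1}\theta_a\rangle,$$

where $S_b$ is formed from the directions of the children of $b$. The $\gamma_b$ are i.i.d., independent of the $\theta_b$, and distributed as in Lemma 1.

At $a$, use $s_b=1+\eta'\xi_b$, where $\xi_b$ is the centered version of $\operatorname{clip}(\gamma_b-\kappa)$. Then $\mathbb E[\xi\gamma]=(2+o(1))/r$ and $\mathbb E[\xi^2\gamma]\lesssim1/r$. For a small constant $\eta'$, Lemma 2 bounds the conditional value of $T_{k+2}$ by $C+(1-c/r)T_k$.

A deletion occurs in the top two levels with probability $O(r^{-2})$. If all vertices concerned keep at least $3r/2$ children, (F3) gives the bound $CT_k$. The remaining event has probability at most $e^{-cr}$. Altogether,

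$$T_{k+2}\le C+(1-c/r)T_k,$$

so $T_k\le Cr$ for a large fixed $k$. Additional observations only decrease covariances. By (F1), w.h.p. $\operatorname{tr}(J'^TJ'+\alpha)^{-1}\le Cr^2n$, which implies the claim. ∎

**Lemma 14.** *W.h.p., for every field with $|h|_1\le n$ and $|Jh|_1\le\alpha n$, there is $\Gamma$ with $\|\Gamma\|\le r^4$ such that $|h_a-(\Gamma\star\theta)_a|\le r^{-10}$ at all but $r^{-10}n$ vertices.*

*Proof.* Let $\mathcal K(G)$ be the set of these fields, and define $\mathcal K(G')\supset\mathcal K(G)$ in the same way.

*Covering.* For $h\in\mathcal K(G)$, the set $F$ of edges with $|(Jh)_{ab}|>\sqrt\alpha$ has size at most $\sqrt\alpha\,n$. Let $J_F$ be $J$ with these edges removed. Then $|J_Fh|_2^2\le\alpha^{3/2}n$. Hence $h$ is within $2\alpha^{1/4}n$, in $|\cdot|_1$, of the spectral subspace of $J_F^TJ_F$ for $[0,\alpha]$.

By Lemma 13 and interlacing, this subspace has dimension at most $2\sqrt\alpha\,n$. Cover a ball in it, and take the union over $F$. This gives a net for $\mathcal K(G)$ of radius $r^{-54}n$ and cardinality at most $\exp(\alpha^{1/3}n)$. The same construction applies to $G'$. Each net is determined by its own graph and the factors.

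*From edges to all pairs.* Put

$$\psi_h(i,j)=\min\big(1,|\langle h_i,\theta_j\rangle+\langle\theta_i,h_j\rangle|\big).$$

Let $E_0$ be the set of deleted edges, so that $|E_0|=(1+o_n(1))qdn$ w.h.p. Consider three averages of $\psi_h$:

- $\Psi_1$, over all $n^2$ pairs;
- $\Psi_2$, over the pairs formed by the row of one edge of $E_0$ and the column of any edge of $E_0$;
- $\Psi_3$, over the edges of $E_0$.

Moving $h$ to a net point changes each average by at most $2r^{-50}$.

Given $G$ and the factors, the deletions are independent. For fixed $h$, the bounded differences inequality gives $|\Psi_1-\Psi_2|\le r^{-50}$ except with probability $C\exp(-cr^{-100}q^4n)$.

Given $G'$ and the factors, the freed half-edges are matched uniformly. Concentration for random permutations gives $|\Psi_2-\Psi_3|\le r^{-50}$ with the same error bound.

Since $\alpha^{1/3}\ll r^{-116}$, we may take union bounds over the two nets. For $h\in\mathcal K(G)$ we have $\Psi_3\le\alpha n/|E_0|$. Therefore $\Psi_1\le Cr^{-50}$ throughout $\mathcal K(G)$.

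*Identifying $\Gamma$.* Call an $r$-tuple of rows, or of columns, a *frame* if its matrix of directions has least singular value at least $r^{-2}$. By the law of large numbers, at least half of all tuples are frames. Any set omitting at most $n/(4r)$ vertices of one class therefore contains a frame.

Call a pair *bad* if $\psi_h>r^{-25}$. Call a column *bad* if it lies in more than $r^{-12}n$ bad pairs. At most $Cr^{-13}n$ columns are bad. Choose a frame of columns that are not bad and have $|h_j|\le8r$. Define $\Gamma$ by $-\Gamma^T\theta_j=h_j$ on this frame, so that $\|\Gamma\|\le r^4$.

The field $h'=h-\Gamma\star\theta$ vanishes on the frame and has $\psi_{h'}=\psi_h$. All but $r^{-11}n$ rows form no bad pair with the frame, and these rows satisfy $|h_i'|\le r^{-22}$. For each column $j$ that is not bad, choose a frame of such rows forming no bad pair with $j$. This gives $|h_j'|\le r^{-19}$. ∎

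### 5.5 Local linear convergence

Call a set $\mathcal C$ of good, active vertices a *core* if $|\mathcal C^c|\le9\delta n$ and each of its vertices has at most two neighbors outside it. Define

$$\Phi(u,\mathcal C)=\inf_{A\in GL_r}|(u-A\cdot x)_{\mathcal C}|_2^2,\qquad\mathcal B(u)=\sum_iu_iu_i^T-\sum_ju_ju_j^T.$$

**Lemma 15.** *W.h.p., the following holds for every core $\mathcal C$ and field $u$. Suppose that $|u_a|\le3$ at active vertices, $|u_a|\le4$ elsewhere, $\Phi(u,\mathcal C)\le\delta n$ and $\|\mathcal B(u)\|\lesssim\sqrt\delta\,n$. Then the infimum is attained at a matrix $A$ with singular values in $[0.9,1.1]$. With $h=(u-A\cdot x)_{\mathcal C}$, the direction $v$ of Step 3 satisfies*

$$\sum_{a\in\mathcal C}\langle v_a,h_a\rangle\ge\frac\alpha4|h|_2.$$

*Proof.* On each vertex class, $\sum_{a\in\mathcal C}x_ax_a^T=(n/r)I+O(\sqrt\delta\,n)$. Any $A$ with cost at most $2\delta n$ therefore has $\|A\|^2,\|A^{-1}\|^2\lesssim r$ and

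$$\mathcal B(u)=\frac nr\big(AA^T-(AA^T)^{-1}\big)+O(r\sqrt\delta\,n).$$

This proves the first claim. Put $z=A\cdot x$, and define $\tilde h_i=A^{-1}h_i/|x_i|$ and $\tilde h_j=A^Th_j/|x_j|$. The norms $|\tilde h_a|$ and $|h_a|$ agree within a factor of two. We claim that

$$|J\tilde h|_1\ge\alpha|\tilde h|_1. \tag{13}$$

Suppose not. Rescale $h$ so that $|\tilde h|_1=n$, and take $\Gamma$ from Lemma 14. The field $k=(\tilde h-\Gamma\star\theta)_{\mathcal C}$ satisfies $|Jk|_1\le\alpha n+9dr^4\delta n$. Lemma 12, with $B=1$ and $U$ the exceptional set of Lemma 14, gives $|k|_1\le r^{-3}n$.

Thus $h=h'+k'$, where $h'=((A\Gamma A^{-1})\star z)_{\mathcal C}$ and $|k'|_1\le2r^{-3}n$. Optimality of $A$ gives $h\perp h'$. Hence

$$\frac{cn}r\|\Gamma\|^2\le|h'|_2^2\le C\|\Gamma\|\,|k'|_1.$$

It follows that $\|\Gamma\|\lesssim r^{-2}$ and $|\tilde h|_1\lesssim r^{-2}n$, a contradiction. This proves (13).

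On an edge inside $\mathcal C$, the residual is $|x_a||x_b|(J\tilde h)_{ab}+\langle h_a,h_b\rangle$. This edge therefore contributes at least

$$0.8\,|(J\tilde h)_{ab}|-2|h_a||h_b|$$

to $\sum_a\langle v_a,h_a\rangle$. An edge leaving $\mathcal C$ at $a$ contributes at least $-3|h_a|$, and it has $|(J\tilde h)_{ab}|\le2|h_a|$.

Let $U$ consist of the vertices of $\mathcal C$ that have $|h_a|>\delta^{1/4}$ or a neighbor outside $\mathcal C$. Then $|U|\le2\sqrt\delta\,n$. Since $|h_a|\le5$, orienting the edges inside $U$ bounds their total $\sum|h_a||h_b|$ by $10|h_U|_1$. Every other edge inside $\mathcal C$ has an endpoint with $|h_a|\le\delta^{1/4}$. Consequently,

$$\sum_{a\in\mathcal C}\langle v_a,h_a\rangle\ge0.8\,|J\tilde h|_1-C|\tilde h_U|_1-Cd\delta^{1/4}|\tilde h|_1.$$

By Lemma 12 with $B=401$ and by (13), this is at least $\frac\alpha2|\tilde h|_1\ge\frac\alpha4|h|_2$. ∎

*Proof of Theorem 6.* We maintain a core $\mathcal C_t$, for the analysis only. Initially remove all vertices that are not good, and later remove vertices as they are deactivated. Call these removed vertices *seeds*. After each removal, repeatedly remove any vertex with at least three removed neighbors.

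Suppose there are at most $3\delta n$ seeds, and $k$ further vertices have been removed. By (F2), $3k\le2(3\delta n+k)$ throughout this process. Hence $|\mathcal C_t^c|\le9\delta n$.

*Step 3.* Put $v_a=0$ at inactive vertices. Then $|v|_2\le H$ and $\sum_t\mu_t^2H^2=\delta n$. No vertex moves by more than one in a step, so the norm assumptions of Lemma 15 hold. The terms linear in $\mu_t$ cancel in the update of $\mathcal B(u)$. Its total change is thus at most $\delta n$, and it starts at $O(\sqrt\delta\,n)$ by (5).

We show by induction that $\Phi_t:=\Phi(u^{(t)},\mathcal C_t)\le\rho_t^2$ and that there are at most $3\delta n$ seeds. Keep $A$ and $\mathcal C_t$ fixed during step $t$. By Lemma 15, the new squared distance is at most

$$\Phi_t-\frac\alpha2\mu_t\sqrt{\Phi_t}+\mu_t^2H^2\le\rho_{t+1}^2.$$

The inequality holds at $\sqrt{\Phi_t}=0$ and at $\sqrt{\Phi_t}=\rho_t$, and in between by convexity.

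Shrinking the core only decreases the distance. Removing a deactivated core vertex decreases its square by at least one, because $|u_a|>3$ while $|(A\cdot x)_a|\le1.25$. The number of such seeds is therefore at most $\Phi_0+\sum_t\mu_t^2H^2\le2\delta n$. This closes the induction.

*Step 4.* At the end of Step 3, there is a factorization $z=A\cdot x$ with $|u_a-z_a|\le\rho$ outside a set $U$ of size at most $9\delta n$. Here $\rho$ is the final $\rho_t$.

W.h.p., all $|z_a|\le\log n$, and the vectors $z_b$ at any $r$ neighbors of any vertex have least singular value at least $n^{-2}$. The latter follows by a union bound over $O_r(n)$ square Gaussian matrices, since $A$ is well conditioned.

Suppose $a$ has at most 12 neighbors in $U$. The choice $v=z_a$ shows that the minimum in Step 4 is at most $\rho\log n$. The optimal set $I$ contains at least $d-24\ge r$ vertices outside $U$. On these, $|\langle v-z_a,u_b\rangle|\le2\rho\log n$. Hence $|v-z_a|\le n^3\rho$, as long as $\rho\le n^{-3}$.

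For nonempty $U$, fewer than $|U|/2$ vertices have 13 or more neighbors in $U$. Otherwise, $k=\lceil|U|/2\rceil$ of them would span with $U$ at least $13k/2$ edges on at most $3k$ vertices, contrary to (F2).

Each repetition thus halves the exceptional set and multiplies $\rho$ by at most $n^3$. At the end, $|u_a-z_a|\le\varepsilon n^{-4}$ at every vertex, which gives $\|\hat X-X_0\|_F\le\varepsilon$. The operation count follows from the definition of $\rho_t$. ∎

## Appendix A. Proofs of the preliminary statements

### A.1 Proof of Lemma 1

Let $R=(S+\lambda)^{-1}$, $\gamma=\langle\omega_0,R\omega_0\rangle$ and $\vartheta=\lambda\kappa(\lambda)$. By (F3), $\vartheta\ge c\lambda$ and $1-\vartheta\ge c$.

Omitting $\omega_k$ changes $\operatorname{tr}R$ by

$$\frac{|R^{(k)}\omega_k|^2}{1+\langle\omega_k,R^{(k)}\omega_k\rangle}.$$

This quantity is tame and lies within $o(1)$ of a constant in $L^2$, uniformly in $\lambda$. By (F5), $\operatorname{tr}R/r$ has variance $o(1/r)$ and centered $L^p$ norms $O_p(r^{-1/2})$. Given $R$, the centered $L^p$ norms of $\gamma$ are $O_p(\|R\|r^{-1/2})$, and

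$$\operatorname{Var}(\gamma\mid R)=\frac2{r+2}\Big(\frac{\operatorname{tr}R^2}r-\frac{(\operatorname{tr}R)^2}{r^2}\Big).$$

Thus $\|\gamma-\kappa(\lambda)\|_p=O_p(r^{-1/2})$ and $\operatorname{Var}\gamma=\frac2r(1+O(\lambda)+o(1))$.

Let $R_+=(S+\omega_0\omega_0^T+\lambda)^{-1}$. The $2r+1$ leverage scores $\langle\omega_k,R_+\omega_k\rangle$ are exchangeable and sum to $r-\lambda\operatorname{tr}R_+$. The score of $\omega_0$ is $\gamma/(1+\gamma)$. Therefore

$$\mathbb E\frac\gamma{1+\gamma}=\frac{r(1-\vartheta)+O(\lambda)}{2r+1}=\frac{1-\vartheta}2-\frac1{4r}+O(\lambda/r)+o(1/r).$$

Taylor's formula at $\kappa(\lambda)=1+O(\lambda)+o(1)$ gives

$$\mathbb E\frac\gamma{1+\gamma}=\frac{\kappa(\lambda)}{1+\kappa(\lambda)}-\frac1{4r}+O(\lambda/r)+o(1/r).$$

The two terms $1/(4r)$ cancel. Hence $\kappa(\lambda)=\frac{1-\vartheta}{1+\vartheta}+O(\lambda/r)+o(1/r)$, and the claims follow. ∎

### A.2 Proof of Lemma 2

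Let $R'=(\sum_{k\ge2}\omega_k\omega_k^T/s_k)^{-1}$, and put

$$\Lambda(s)=2\,\mathbb E\frac{|R'\omega_1|^2}{(s+\langle\omega_1,R'\omega_1\rangle)^2}.$$

By the Sherman–Morrison formula, the quantity to be bounded is $\mathbb E[\Lambda(s_1)\chi_1]$. By (F3), $c\le-\Lambda'\le C$ and $|\Lambda''|\le C$ on $[1/2,3/2]$.

If the noise variances were $s_k$, the Gauss–Markov theorem would make these weights at least as good as equal weights. Since $\mathbb Es_k=1$, this gives $\mathbb E[\Lambda(s_1)s_1]\le\kappa$. Therefore

$$\mathbb E[\Lambda(s_1)\chi_1]\le\kappa\,\mathbb E\chi+\mathbb E\big[\Lambda(s_1)(\chi_1-s_1\mathbb E\chi)\big].$$

Insert $\Lambda(s_1)=\Lambda(1)+\Lambda'(1)\eta\xi_1+O(\eta^2\xi_1^2)$. The constant term contributes zero, and the other terms give the claim with $\Lambda_1=-\Lambda'(1)$. ∎

## Appendix B. Proof of Lemma 11

Fix $e,f$, and put $Y=\langle W_e^{(t)},W_f^{(t)}\rangle$. We first show that

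$$\mathbb E(Z_{ef}-Y)^2\le C_r\varpi^t+o_n(1). \tag{14}$$

*Integrating the factors.* Consider a chain of $k$ edges with end factors $x,x'$, and integrate over its interior factors. The product of its entries has mean $r^{1-k}\langle x,x'\rangle$. The product of its squared entries has mean at most $((r+2)/r^2)^{k-1}|x|^2|x'|^2$.

*Pairs of paths.* Expand $\mathbb EZ_{ef}^2$ over pairs $(P,P')$. An *excursion* is a subpath of $P'$ whose endpoints lie on $P$ and whose edges and interior vertices do not. Suppose there are $k$ excursions and $s$ common edges.

Explore the matching along $P$ and then along $P'$. There are at most $(2\ell)^{3k}$ choices for the lengths and end positions of the excursions. The path $P$ and each excursion must end at a prescribed vertex, which has probability at most $2/n$ each time. The expected number of such pairs is thus at most

$$\frac{C_r}n\Big(\frac{C_r\ell^3}n\Big)^kD^{2\ell-s}.$$

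The union consists of $O(k+1)$ chains, and each factor occurs with degree at most four. The mean product of entries is therefore at most $C_r^{k+1}r^{-2\ell}(r+2)^s$ in absolute value. With the normalization in (1), these pairs contribute at most

$$C_r\,n\,(C_r\ell^3/n)^k\,\varpi^s.$$

The case $k=0$ contributes $O_r(n\varpi^\ell)=o_n(1)$. The cases $k\ge2$ together contribute $o_n(1)$.

For $k=1$, the paths share an initial segment of length $s_1$ and a final segment of length $s_2$. These numbers determine the length and position of the excursion. The contribution is then at most $C_r\varpi^{s_1+s_2}$, and the terms with $\max(s_1,s_2)\ge t$ sum to $O_r(\varpi^t)$.

*Main terms.* Condition on the two neighborhoods of depth $t$, including their factors. If they are not disjoint trees, or if the middle part of a path re-enters them, an additional coincidence in the matching is needed. By the same count, these configurations contribute $o_n(1)$ to $\mathbb EZ_{ef}^2$ and to $\mathbb E[Z_{ef}Y]$.

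Otherwise, two boundary vertices $b,b'$ are joined by an expected number $(1+o_n(1))D^{\ell-2t+1}/(dn)$ of middle parts. Each has mean weight $rD^{2t-\ell}\langle x_b,x_{b'}\rangle$. Hence $\mathbb E[Z_{ef}Y]=\mathbb EY^2+o_n(1)$.

For two disjoint middle parts, these expressions multiply. The pairs with $s_1,s_2<t$ therefore reproduce all terms of $\mathbb EY^2$ in which no boundary vertex is repeated. The omitted terms total $O_r(\varpi^t)$. Thus $\mathbb EZ_{ef}^2=\mathbb EY^2+O_r(\varpi^t)+o_n(1)$, which proves (14).

*Factorization.* Let $\mathbf W$ and $\mathbf W'$ have as rows the vectors $W_e^{(t)}$ on the two sides of the graph. By (F1) and bounded fourth moments, both Gram matrices, divided by $dn$, converge in probability to $(m_t/r)I$. By (14) and Markov's inequality, $\|Z-\mathbf W\mathbf W'^T\|_F/n$ tends to zero in probability as $n\to\infty$ and then $t\to\infty$. Balanced rank-$r$ factors are stable under such perturbations, up to a common orthogonal matrix; see, e.g., [25]. This gives the stated approximation.

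*Computation.* Color the vertices independently with $\ell+1$ colors. The sum over paths with distinct colors can be computed by dynamic programming in $2^\ell\operatorname{poly}(n)$ operations [1, 11]. Each path has distinct colors with the same probability, which is at least $e^{-\ell-1}$. Dividing by it gives an unbiased estimate of $Z_{ef}$.

Along a self-avoiding path, $\mathbb E\prod|y_{ab}|\le1$. By Markov's inequality, w.h.p. all these estimates are bounded by $n^{O(\log r)}$, for every coloring. Averaging over $n^{O(\log r)}$ colorings therefore gives all entries of $Z$ to accuracy $1/n$ w.h.p. This error does not affect the preceding argument. ∎
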